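\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Bin}{Bin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Oriented colorings of graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the \emph{oriented coloring} problem, which asks for a proper vertex coloring of an oriented graph in which all arcs between any two color classes point the same way. Kostochka, Sopena, and Zhu (Journal of Graph Theory 1997) proved that the number of colors needed for oriented graphs of maximum degree $\Delta$ lies between $2^{\Delta/2}$ and $2\Delta^2 2^{\Delta}$. We show that $\Delta^{3+o(1)}2^{\Delta/2}$ colors suffice. This determines the exponential growth rate of the oriented chromatic number in the maximum degree, and shows that their lower bound is correct up to a polynomial factor. We obtain the corresponding result for edge-colored graphs and colored mixed graphs as well.
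\end{abstract}

\maketitle

\section{Introduction}

All graphs in this paper are finite and simple, $[M]$ denotes $\{1,\dots,M\}$, and $\log$ is the natural logarithm. An \emph{oriented coloring} of an oriented graph is a proper vertex coloring $\phi$ for which no two arcs $(u,v)$ and $(x,y)$ satisfy $\phi(u)=\phi(y)$ and $\phi(v)=\phi(x)$. In other words, the colors at the two ends of an edge reveal its direction. The \emph{oriented chromatic number} $\chi_o(G)$ of an undirected graph $G$ is the least $k$ such that every orientation of $G$ has an oriented coloring with at most $k$ colors.

We will work in a slightly wider setting. Let $\Sigma$ be a set of $p\geq 2$ \emph{edge types}, equipped with an involution $s\mapsto\overline s$. A \emph{signature} of $G$ is a function $\sigma$ that maps each ordered pair $(u,v)$ of adjacent vertices to an element of $\Sigma$, so that $\sigma(v,u)=\overline{\sigma(u,v)}$. A proper coloring $\phi$ is \emph{consistent} with $\sigma$ if $\sigma(u,v)$ depends only on the pair $(\phi(u),\phi(v))$. We write $\chi_\Sigma(G)$ for the least $k$ such that every signature of $G$ has a consistent coloring with at most $k$ colors. When $p=2$ and the involution exchanges the two types, signatures are orientations, and $\chi_\Sigma(G)=\chi_o(G)$. Finally, $\chi_o(\Delta)$ and $\chi_\Sigma(\Delta)$ denote the largest values of these parameters on graphs of maximum degree at most $\Delta$.

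\subsection{Background}
Oriented colorings were introduced by Courcelle \cite{Courcelle}, and Raspaud and Sopena \cite{RS} showed that $\chi_o$ is bounded in terms of the acyclic chromatic number. We refer to \cite{SopenaSurvey} for a survey. For graphs of bounded degree, Sopena \cite{Sopena} proved that $\chi_o(\Delta)\leq(2\Delta-1)2^{2\Delta-2}$, and Kostochka, Sopena, and Zhu obtained the following bounds.

\begin{theorem}[\cite{KSZ}]\label{thm:KSZ}
For every $\Delta\geq 2$, we have $2^{\Delta/2}\leq\chi_o(\Delta)\leq 2\Delta^2 2^{\Delta}$.
\end{theorem}

The upper bound is proved by coloring the vertices one at a time, and each neighbor that is already colored costs a factor of $2$. This method adapts well to degeneracy: Aravind and Subramanian \cite{AS} showed that a $d$-degenerate graph of maximum degree $\Delta$ satisfies $\chi_o(G)=O(\Delta d2^d)$, and Clow and Stacho \cite{CS} improved the constant factors in both upper bounds. However, a $\Delta$-regular graph has degeneracy $\Delta$, and to our knowledge, no earlier upper bound on $\chi_o(\Delta)$ has an exponential base smaller than $2$. For randomly oriented random $\Delta$-regular graphs, Gunderson and Nir \cite{GN} used the second moment method to obtain a bound of $O(e^{\Delta/2})$, which is still exponentially larger than the lower bound.

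The lower bound in Theorem \ref{thm:KSZ} is a counting argument, which works for every $\Sigma$. A graph with $m$ edges has $p^m$ signatures, and each one can be recovered from a consistent coloring together with a table that lists one edge type for each pair of colors. Hence, we have the following.

\begin{observation}\label{obs:count}
If $G$ has $n$ vertices and $m$ edges, then $k=\chi_\Sigma(G)$ satisfies $k^n p^{\binom k2}\geq p^m$.
\end{observation}

Applying this to $\Delta$-regular graphs with $n\to\infty$ gives $\chi_\Sigma(\Delta)\geq p^{\Delta/2}$.

Other choices of $\Sigma$ have also been studied. The trivial involution gives the homomorphisms of $p$-edge-colored graphs considered by Alon and Marshall \cite{AM}, and a general involution gives the colored mixed graphs of Ne\v{s}et\v{r}il and Raspaud \cite{NR}. For fixed $p$, Das, Nandi, and Sen \cite{DNS} extended Theorem \ref{thm:KSZ} to colored mixed graphs, again with a gap between $p^{\Delta/2}$ and roughly $p^{\Delta}$. In the opposite regime, where $\Delta$ is fixed and $p\to\infty$, a theorem of Gu\'spiel and Gutowski \cite{GG} gives a bound of $O_\Delta(p^{\lceil\Delta/2\rceil})$ for edge-colored graphs. They take an orientation of small out-degree and let each vertex record its out-neighbors and the types of the edges that lead to them. We will also make each vertex responsible for its outgoing edges. However, recording the out-neighbors costs a factor of $\Delta^{\Theta(\Delta)}$, so their bound does not improve Theorem \ref{thm:KSZ} when $p=2$.

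\subsection{Our results}
The upper bound in Theorem \ref{thm:KSZ} is roughly the square of the lower bound, which leaves the following basic question open.

\begin{question}\label{q:main}
What is the exponential growth rate of $\chi_o(\Delta)$? In particular, is it true that $\chi_o(\Delta)=2^{(1/2+o(1))\Delta}$?
\end{question}

Our main theorem gives an affirmative answer, with an error that is only polynomial in $\Delta$.

\begin{theorem}\label{thm:main}
Let $p\geq2$ and $\eps>0$ be fixed, and let $\Delta$ be sufficiently large. If $|\Sigma|=p$ and $G$ is a graph of maximum degree at most $\Delta$, then
\[\chi_\Sigma(G)\leq\Delta^{3+\eps}p^{\Delta/2}.\]
In particular, $2^{\Delta/2}\leq\chi_o(\Delta)\leq\Delta^{3+o(1)}2^{\Delta/2}$.
\end{theorem}

Theorem \ref{thm:main} holds for every graph, and so it also improves the bound of \cite{GN} for random regular graphs. Moreover, it is nearly sharp for each large regular graph individually.

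\begin{corollary}\label{cor:regular}
Under the assumptions of Theorem \ref{thm:main}, if $G$ is $\Delta$-regular and has at least $p^{\Delta}$ vertices, then $p^{\Delta/2-1}\leq\chi_\Sigma(G)\leq\Delta^{3+\eps}p^{\Delta/2}$.
\end{corollary}

For graphs that are far from regular, Observation \ref{obs:count} suggests that the exponent should be the largest edge density of a subgraph. We confirm this at the cost of a logarithmic factor in the number of vertices.

\begin{theorem}\label{thm:density}
Let $p\geq2$ and $\eps>0$ be fixed, and let $\Delta$ be sufficiently large. Let $|\Sigma|=p$, and let $G$ be a graph on $n\geq2$ vertices of maximum degree at most $\Delta$. If $d$ is a positive integer such that $|E(H)|\leq d|V(H)|$ for each subgraph $H$ of $G$, then
\[\chi_\Sigma(G)\leq\Delta^{3+\eps}\,d\,p^{d}\log n.\]
\end{theorem}

Such a graph may have degeneracy $2d$, in which case the earlier bounds on $\chi_o(G)$ contain a factor of $4^d$ in place of $2^d$.

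Our starting point is the method used by Bradshaw and Masa\v{r}\'ik \cite{BM} for single-conflict colorings, which goes back to Aharoni, Berger, Chudnovsky, Havet, and Jiang \cite{ABCHJ}. There, each vertex holds an \emph{inventory} of colors and deletes those that conflict with the random choices at its out-neighbors, and the Lov\'asz Local Lemma ensures that no inventory is exhausted. The deletions never depend on the final color of a neighbor, so the orientation may contain directed cycles, and the in-degrees cost only a logarithmic factor. This suggests replacing a vertex ordering, which may have back-degree $\Delta$, by an orientation of out-degree $\Delta/2$.

In our problem there is a further obstacle. The colors at the ends of an edge must also reveal which end is responsible for it, and for a given auxiliary orientation, this is another instance of the oriented coloring problem. In Section \ref{sec:readable}, we carry out the inventory argument under the assumption that the auxiliary orientation can be read from short vertex labels. In Section \ref{sec:general}, we show that every graph has such an orientation of out-degree at most $\Delta/2$, apart from a set of edges of bounded degeneracy, and we deduce the three results above.

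We do not know whether the factor $\Delta^{3+\eps}$ in Theorem \ref{thm:main} can be replaced by a constant, or whether the factor $\log n$ in Theorem \ref{thm:density} can be removed. Some polynomial dependence on $\Delta$ is needed in Theorem \ref{thm:density}. Indeed, replace each edge of $K_{\Delta+1}$ by a directed path of length two. The resulting graph has $d=2$ and $n=O(\Delta^2)$, while its $\Delta+1$ original vertices receive distinct colors in every oriented coloring.

\section{Readable orientations}\label{sec:readable}

A \emph{partial orientation} $D$ of a graph $G$ gives a direction to some of the edges of $G$ and leaves the others \emph{unoriented}. We write $N^+(v)$ for the set of out-neighbors of $v$ in $D$. The partial orientation is an auxiliary object and has no relation to the signature that we wish to color. A \emph{key function} on $G$ is a map $\kappa:V(G)\to[M]$ that takes distinct values on any two vertices at distance one or two, and we call $\kappa(v)$ the \emph{key} of $v$. We identify $\Sigma$ with $\Z_p$ by an arbitrary bijection, which need not respect the involution in any way.

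\begin{definition}
Let $\lambda$ be a function on $V(G)$. A partial orientation $D$ of $G$ is \emph{readable from $\lambda$} if, for adjacent vertices $u$ and $v$, whether $(u,v)$ is an arc of $D$ depends only on the pair $(\lambda(u),\lambda(v))$.
\end{definition}

Informally, the color of a vertex $v$ will contain a function which takes the key of an out-neighbor and returns the type of the corresponding edge. On all other keys, the function may return anything. Thus $v$ does not have to record who its out-neighbors are, and readability tells us which of the two functions at the ends of an edge to consult. The same saving is used in data structures such as Bloomier filters \cite{CKRT}.

We need two versions of the Lov\'asz Local Lemma.

\begin{theorem}[\cite{EL}; see {\cite[Chapter 5]{AlonSpencer}}]\label{thm:LLL}
Let $(X_v)_{v\in V}$ be independent random variables, and let $\mathcal B$ be a finite family of events, where each $B\in\mathcal B$ is determined by the variables indexed by a nonempty set $V(B)\subseteq V$. Suppose that one of the following holds.
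\begin{enumerate}
\item Each event has probability at most $\delta$ and shares variables with at most $\ell$ other events, where $e\delta(\ell+1)\leq1$.
\item For each $v\in V$, we have $\sum_{B:\,v\in V(B)}2^{|V(B)|}\Pr(B)\leq\frac12$.
\end{enumerate}
Then there is an outcome in which none of the events occurs.
\end{theorem}

Condition (2) is a special case of the asymmetric local lemma with weights $x_B=2^{|V(B)|}\Pr(B)$, since it implies that $\prod_{v\in V(B)}\prod_{B':\,v\in V(B')}(1-x_{B'})\geq2^{-|V(B)|}$.

Our inventories come from the next lemma. The case $q=1$ is the standard random construction of Kleitman and Spencer \cite{KS}.

\begin{lemma}\label{lem:inventory}
Let $1\leq d\leq M$ and $1\leq q\leq p^d$ be integers, and let
\[L=\left\lceil p^d\left(\log\frac{ep^d}{q}+\frac dq\log M\right)\right\rceil.\]
There is a set $S$ of at most $L$ functions $[M]\to\Z_p$ such that for each $X\subseteq[M]$ of size $d$, fewer than $q$ functions $X\to\Z_p$ have no extension in $S$.
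\end{lemma}

\begin{proof}
We form $S$ from $L$ independent uniformly random functions. Given $X$ and $q$ distinct functions on $X$, the probability that none of them has an extension in $S$ is $(1-qp^{-d})^L\leq\exp(-qLp^{-d})$. The number of choices for $X$ and the $q$ functions is less than $M^d(ep^d/q)^q$. By the choice of $L$, the product of these two bounds is at most $1$, so some choice of $S$ works.
\end{proof}

We can now state the main result of this section.

\begin{theorem}\label{thm:readable}
There is an absolute constant $C$ with the following property. Let $M\geq\Delta\geq2$ and $1\leq d,K\leq\Delta$ be integers. Let $G$ be a graph of maximum degree at most $\Delta$, let $\kappa:V(G)\to[M]$ be a key function, and let $\theta$ be a function on $V(G)$ with at most $R$ values. Suppose that $G$ has a partial orientation $D$ which is readable from $(\kappa,\theta)$, has maximum out-degree at most $d$, and whose unoriented edges form a $K$-degenerate graph. Then
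\[\chi_\Sigma(G)\leq C\,KMR\,p^{d+K+1}\log^3(pM).\]
\end{theorem}

\begin{proof}
Fix a signature $\sigma$ of $G$. We deal first with the arcs of $D$. Let $\delta=1/(3\Delta^2)$, and let $S$ be the set given by Lemma \ref{lem:inventory} with $q=\lceil\delta p^d\rceil$. We note that $d/q\leq2\log_2(1/\delta)$. This is clear if $2^d\leq\delta^{-2}$, and otherwise $q\geq\delta2^d>2^{d/2}$, so that $d/q\leq2$. Since also $ep^d/q\leq e/\delta$, we have
\[|S|=O(p^d\log\Delta\log M).\]

Each vertex $v$ receives a \emph{shift} $z(v)\in\Z_p$, chosen independently and uniformly at random, and starts with the inventory $S$. We then delete from the inventory of $v$ each function $g$ such that
\[g(\kappa(w))+z(w)\neq\sigma(v,w)\qquad\text{for some }w\in N^+(v).\]
Let $S_v$ be the set of functions that remain. If $N^+(v)$ is empty, then $S_v=S\neq\emptyset$. For all other vertices, let $B_v$ be the event that $S_v=\emptyset$.

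To bound $\Pr(B_v)$, let $X=\kappa(N^+(v))$. The out-neighbors of $v$ have distinct keys, so
\[\kappa(w)\mapsto\sigma(v,w)-z(w)\qquad(w\in N^+(v))\]
is a uniformly random function $X\to\Z_p$, and $B_v$ occurs exactly when this function has no extension in $S$. Choose a set $X'\supseteq X$ of $d$ keys, and extend the function to $X'$ by independent uniform values. If $B_v$ occurs, then the extended function also has no extension in $S$. Therefore,
\[\Pr(B_v)\leq(q-1)p^{-d}<\delta.\]
The event $B_v$ is determined by the shifts on $N^+(v)$, so it shares variables with at most $d(\Delta-1)\leq\Delta^2-1$ other events. As $e\delta\Delta^2<1$, Theorem \ref{thm:LLL}(1) allows us to fix the shifts so that every $S_v$ is nonempty. We choose $g_v\in S_v$ arbitrarily for each vertex $v$, and we obtain
\begin{equation}\label{eq:arc}
\sigma(v,w)=g_v(\kappa(w))+z(w)\qquad\text{for every arc }(v,w)\text{ of }D.
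\end{equation}

Next, let $F$ be the spanning subgraph of $G$ formed by the unoriented edges. For $F$, we use a version of the greedy argument from \cite{KSZ,AS,CS}. Lemma \ref{lem:inventory}, applied with $K$ in place of $d$ and with $q=1$, gives a set $S'$ of size $O(Kp^K\log(pM))$ that contains an extension of every function from a set of at most $K$ keys to $\Z_p$. We will choose $f_v\in S'$ for each vertex $v$ so that
\begin{equation}\label{eq:edge}
\sigma(u,v)=f_u(\kappa(v))+f_v(\kappa(u))\qquad\text{whenever }uv\in E(F)\text{ and }\kappa(u)<\kappa(v).
\end{equation}
Order the vertices so that each has at most $K$ earlier neighbors in $F$, and make the choices in this order. When we reach $v$, the equation for the edge joining $v$ to an earlier neighbor $u$ prescribes the value of $f_v(\kappa(u))$. There are at most $K$ such neighbors and their keys are distinct, so a suitable $f_v\in S'$ exists.

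Finally, we color each vertex $v$ with
\[\phi(v)=\bigl(\kappa(v),\theta(v),z(v),g_v,f_v\bigr).\]
This coloring is proper, since adjacent vertices have distinct keys. Suppose that $u$ and $v$ are adjacent. By readability, the pair $(\phi(u),\phi(v))$ determines whether $D$ directs the edge from $u$ to $v$, directs it from $v$ to $u$, or leaves it unoriented. In each case, (\ref{eq:arc}) or (\ref{eq:edge}) then expresses $\sigma(u,v)$ or $\sigma(v,u)$ in terms of the two colors, and $\sigma(u,v)=\overline{\sigma(v,u)}$. Hence $\phi$ is consistent with $\sigma$. It uses at most $MRp|S||S'|$ colors, which gives the stated bound.
\end{proof}

\section{General graphs}\label{sec:general}

In this section, we construct the partial orientations required by Theorem \ref{thm:readable}. Each vertex will have a key and a \emph{price}. The direction of an edge is decided by comparing the prices at its ends, after adding an offset that depends on the two keys, and the edge is left unoriented if the comparison ends in a tie. A vertex with too many outgoing arcs can shed them by raising its price, as in auction algorithms for the assignment problem \cite{Bertsekas}. The final prices depend on the whole graph in a way that we do not control. We therefore begin by choosing the offsets and keys so that ties are rare for \emph{every} choice of prices.

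Fix $0<\eta\leq1$, and let $\Delta$ be sufficiently large in terms of $\eta$. Let $M=\lceil\Delta^{2+\eta}\rceil$, and let $N=2h+1$ be the smallest odd integer that is at least $\Delta^{1+\eta}$. We may assume that $MN+1\leq\Delta^6$. A \emph{label} is a pair $(a,x)\in[M]\times\Z_N$, consisting of a key $a$ and a price $x$. An \emph{offset function} is a map $\omega:[M]^2\to\Z_N$ with $\omega(b,a)=-\omega(a,b)$ for all $a$ and $b$. Given $\omega$, two labels $(a,x)$ and $(b,y)$ are \emph{tied} if $a\neq b$ and
\[x-y+\omega(a,b)=0.\]
This relation is symmetric. Given $\kappa:V(G)\to[M]$ and $\theta:V(G)\to\Z_N$, we call an edge $uv$ \emph{tied} if the labels $(\kappa(u),\theta(u))$ and $(\kappa(v),\theta(v))$ are tied.

\begin{theorem}\label{thm:ties}
There exist a positive integer $K$, depending only on $\eta$, and an offset function $\omega$ with the following property. Every graph $G$ of maximum degree at most $\Delta$ has a key function $\kappa:V(G)\to[M]$ such that for every $\theta:V(G)\to\Z_N$, the tied edges form a $K$-degenerate graph.
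\end{theorem}

\begin{proof}
Let $t=\lceil13/\eta\rceil$ and $\gamma=\eta/12$, and choose $K$ so that
\[\Pr\bigl(\Bin(K,\gamma/2)<t\bigr)\leq\gamma/2.\]
We first choose the offsets.

\begin{claim}\label{claim:offsets}
There is an offset function $\omega$ such that the following holds for every set $Y$ of at most $\Delta$ labels with pairwise distinct keys. Among the labels whose keys do not appear in $Y$, fewer than $\Delta$ are tied with at least $t$ members of $Y$.
\end{claim}

\noindent\textit{Proof of Claim~\ref{claim:offsets}.}
We choose the values $\omega(a,b)$ with $a<b$ independently and uniformly from $\Z_N$, and we set $\omega(b,a)=-\omega(a,b)$ and $\omega(a,a)=0$. If the conclusion fails, then there are a set $Y$ as above, a set $X$ of $\Delta$ labels whose keys do not appear in $Y$, and, for each label in $X$, a set of $t$ members of $Y$ that are tied with it. There are at most $(MN+1)^\Delta\leq\Delta^{6\Delta}$ choices for each of $X$ and $Y$, and then at most $\Delta^{t\Delta}$ choices for the $t$-element sets.

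Fix these choices. A tie between $(a,x)\in X$ and $(b,y)\in Y$ prescribes the value $\omega(a,b)=y-x$. Suppose that two of the $t\Delta$ required ties concern the same unordered pair of keys. Since the keys in $Y$ are distinct and do not appear in $X$, these two ties involve the same member $(b,y)$ of $Y$ and two labels $(a,x),(a,x')\in X$ with $x\neq x'$. Then they cannot both hold. If there is no such pair of ties, then the required ties are independent events, and they all hold with probability $N^{-t\Delta}$. Hence, the probability of failure is at most
\[\Delta^{12\Delta}\left(\frac\Delta N\right)^{t\Delta}\leq\Delta^{(12-\eta t)\Delta}<1.\]
\hfill$\diamondsuit$\smallskip

We fix such a function $\omega$. Given $G$, we choose the keys $\kappa(v)\in[M]$ independently and uniformly at random, and we define two kinds of bad events. For each pair of vertices $u,v$ at distance one or two, let $A_{uv}$ be the event that $\kappa(u)=\kappa(v)$. For each nonempty set $U\subseteq V(G)$ that induces a connected subgraph, let $B_U$ be the event that both of the following hold:
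\begin{enumerate}
\item[(a)] any two vertices of $U$ at distance one or two in $G$ have distinct keys;
\item[(b)] for some $\theta:U\to\Z_N$, each vertex of $U$ is incident with more than $K$ tied edges of $G[U]$.
\end{enumerate}
The event $B_U$ is determined by the keys on $U$.

\begin{claim}\label{claim:dense}
If $|U|=s$, then $\Pr(B_U)\leq\bigl(2\Delta^{-1-\eta/2}\bigr)^s$.
\end{claim}

\noindent\textit{Proof of Claim~\ref{claim:dense}.}
We count the assignments of keys to $U$ for which $B_U$ occurs. Consider one of them, together with prices $\theta$ as in (b). We first show that there is a set $Z\subseteq U$ of size at most $\gamma s$ such that each vertex of $U\setminus Z$ is joined to $Z$ by at least $t$ tied edges. Select each vertex of $U$ independently with probability $\gamma/2$. Let $Z$ consist of the selected vertices and of all vertices that are joined to the selected ones by fewer than $t$ tied edges. By (b) and the choice of $K$, the expected size of $Z$ is at most $\gamma s$, so a set of the required kind exists.

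There are at most $2^s$ choices for $Z$, and at most $(MN)^{\gamma s}\leq\Delta^{\eta s/2}$ choices for the labels on $Z$. Given these, consider a vertex $v\in U\setminus Z$, and let $Y$ be the set of labels of all neighbors of $v$ in $G$ that belong to $Z$. By (a), these neighbors have pairwise distinct keys, none of which is the key of $v$. Furthermore, the label of $v$ is tied with at least $t$ members of $Y$. By Claim \ref{claim:offsets}, there are fewer than $\Delta$ possibilities for the label of $v$. Thus $B_U$ occurs for at most $(2\Delta^{1+\eta/2})^s$ of the $M^s\geq\Delta^{(2+\eta)s}$ assignments of keys to $U$.
\hfill$\diamondsuit$\smallskip

A vertex $v$ is at distance one or two from at most $\Delta^2$ vertices, and it belongs to at most $(e\Delta)^s$ sets of size $s$ that induce connected subgraphs (see, for example, \cite{BCKL}). Therefore, the sum in Theorem \ref{thm:LLL}(2) is at most
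\[\frac{4\Delta^2}{M}+\sum_{s\geq1}(e\Delta)^s\,2^s\bigl(2\Delta^{-1-\eta/2}\bigr)^s\leq4\Delta^{-\eta}+\sum_{s\geq1}\bigl(4e\Delta^{-\eta/2}\bigr)^s,\]
which is less than $\frac12$ for large $\Delta$. Hence, we may fix $\kappa$ so that no bad event occurs.

Since no event $A_{uv}$ occurs, $\kappa$ is a key function. Suppose that for some $\theta$, the graph of tied edges is not $K$-degenerate. Then it has a connected subgraph of minimum degree greater than $K$. The vertex set $U$ of this subgraph satisfies (a) and (b), so $B_U$ occurs, which is a contradiction.
\end{proof}

It remains to choose the prices. In both of the following proofs, we may assume that $\eps\leq3$, and we take $K$, $\omega$, and $\kappa$ from Theorem \ref{thm:ties} with $\eta=\eps/3$. We represent the elements of $\Z_N$ by the integers $-h,\dots,h$, and we note that this representation commutes with negation. For Theorem \ref{thm:main}, the prices lie on the cycle $\Z_N$, which keeps their number independent of the size of $G$.

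\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\theta:V(G)\to\Z_N$ and adjacent vertices $u,v$, let $\gap(u,v)\in\{-h,\dots,h\}$ be the representative of
\[\theta(u)-\theta(v)+\omega(\kappa(u),\kappa(v)).\]
Then $\gap(v,u)=-\gap(u,v)$. We choose $\theta$ so as to minimize
\[\Phi(\theta)=\sum_{uv\in E(G)}|\gap(u,v)|,\]
and we let $(u,v)$ be an arc of $D$ exactly when $\gap(u,v)<0$. The partial orientation $D$ is readable from $(\kappa,\theta)$. Its unoriented edges are the tied edges, and these form a $K$-degenerate graph by Theorem \ref{thm:ties}.

Consider a vertex $u$, and suppose that we add $1$ to $\theta(u)$ modulo $N$. For each $v\in N^+(u)$, we have $-h\leq\gap(u,v)\leq-1$, so $|\gap(u,v)|$ decreases by $1$. For each other neighbor $v$ of $u$, the quantity $|\gap(u,v)|$ increases by at most $1$, and the remaining terms of $\Phi$ do not change. By the minimality of $\Phi(\theta)$,
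\[0\leq-|N^+(u)|+\bigl(\deg(u)-|N^+(u)|\bigr).\]
Hence, $D$ has maximum out-degree at most $\lfloor\Delta/2\rfloor$.

We now apply Theorem \ref{thm:readable} with $d=\lfloor\Delta/2\rfloor$ and $R=N$. As $K$ and $p$ do not depend on $\Delta$, we obtain
\[\chi_\Sigma(G)=O_{p,\eta}\bigl(MN\,p^{\Delta/2}\log^3\Delta\bigr)=O_{p,\eta}\bigl(\Delta^{3+2\eta}p^{\Delta/2}\log^3\Delta\bigr),\]
which is at most $\Delta^{3+\eps}p^{\Delta/2}$ when $\Delta$ is large.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
The upper bound is Theorem \ref{thm:main}. Let $n=|V(G)|$ and $k=\chi_\Sigma(G)$. If $k^2>n$, then $k>p^{\Delta/2}$. Otherwise, Observation \ref{obs:count} gives $k^np^n\geq p^{n\Delta/2}$, and so $k\geq p^{\Delta/2-1}$.
\end{proof}

For Theorem \ref{thm:density}, we use integer prices. We bound their range by showing that their level sets shrink geometrically, which is a standard argument for orientations of small out-degree (compare \cite{BF}).

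\begin{proof}[Proof of Theorem \ref{thm:density}]
Each subgraph $H$ of $G$ has at most $\Delta|V(H)|/2$ edges, so we may assume that $d\leq\lceil\Delta/2\rceil$, and hence that $d+K\leq\Delta$. For a function $\theta$ from $V(G)$ to the nonnegative integers, we now define
\[\gap(u,v)=\theta(u)-\theta(v)+\omega(\kappa(u),\kappa(v))\]
as an integer, where $\omega$ takes values in $\{-h,\dots,h\}$. As before, $\gap(v,u)=-\gap(u,v)$, and $(u,v)$ is an arc of $D$ exactly when $\gap(u,v)<0$. Thus $D$ is readable from $(\kappa,\theta)$. An edge with gap $0$ is tied with respect to the prices $\theta$ taken modulo $N$. Hence, for every $\theta$, the unoriented edges form a $K$-degenerate graph.

We start with $\theta=0$, and as long as some vertex has out-degree greater than $d+K$, we raise the price of one such vertex by $1$. At every stage, each vertex $u$ of positive price has at least $d+K+1$ neighbors $v$ with $\gap(u,v)\leq0$. Indeed, this holds immediately after the price of $u$ is raised, and raising other prices does not increase $\gap(u,v)$.

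Consider any stage of the process, and let $V_j=\{v:\theta(v)\geq j\}$ for each integer $j$. For $j\geq1$, we count the ordered pairs $(u,v)$ of adjacent vertices with $u\in V_j$ and $\gap(u,v)\leq0$. There are at least $(d+K+1)|V_j|$ such pairs. Each of them satisfies $\theta(v)\geq\theta(u)-h$, and so comes from an edge of $G[V_{j-h}]$. An edge gives two pairs only if it is an unoriented edge of $G[V_j]$, and there are at most $K|V_j|$ such edges. Therefore,
\[(d+K+1)|V_j|\leq d|V_{j-h}|+K|V_j|,\]
which means that $|V_j|\leq\frac d{d+1}|V_{j-h}|$. For $i=\lfloor(d+1)\log n\rfloor+1$, it follows that
\[|V_{ih}|\leq n\exp\left(-\frac i{d+1}\right)<1.\]
Thus all prices stay below $ih$, and the process terminates.

At termination, $D$ has maximum out-degree at most $d+K$, and $\theta$ takes at most $R=ih=O(Nd\log n)$ values. Theorem \ref{thm:readable}, applied with $d+K$ in place of $d$, gives
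\[\chi_\Sigma(G)=O_{p,\eta}\bigl(\Delta^{3+2\eta}\,d\,p^d\log n\,\log^3\Delta\bigr),\]
which is at most $\Delta^{3+\eps}\,d\,p^d\log n$ when $\Delta$ is large.
\end{proof}

\end{document}
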